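\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Sp}{\mathbb S}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\one}{\mathbf 1}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\Tr}{\mathcal T}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Mx}{\mathcal M}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\title{On the relaxation to equilibrium for the\\ Boltzmann--Enskog equation with large data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
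\maketitle

\begin{abstract}
We study the Boltzmann--Enskog equation for hard spheres on the three-dimensional torus. The initial datum is any nonnegative function with finite entropy and four velocity moments. We prove that there is a unique global solution and that its collision rate, integrated along straight lines, obeys a bound which is uniform in time. At every density, the fourth moment stays bounded and the solution approaches the set of steady states strongly. If the spheres fill at most one fifth of the volume, every solution converges exponentially fast to the global Maxwellian, at a rate determined by the conserved quantities. We assume no smallness, regularity, positivity or a priori bound.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

This paper proves that a gas of hard spheres governed by the Boltzmann--Enskog equation returns to equilibrium exponentially fast, however far from equilibrium it starts. For the spatially inhomogeneous Boltzmann equation in three dimensions, such statements are available only under a smallness condition or under bounds that are assumed to hold for all time. We show that no such hypothesis is needed when the diameter of the spheres is kept in the collision operator.

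The equation is
\begin{equation}\label{eq:enskog}
\partial_t f+v\cdot\nabla_x f=Q(f,f),\qquad f(0)=f_{\rm in},
\end{equation}
for $f(t,x,v)\ge0$, $x\in\T^3=\R^3/\Z^3$ and $v\in\R^3$. Here $Q(g,h)=Q^+(g,h)-g\,\nu[h]$, with
\begin{align*}
Q^+(g,h)(x,v)&=a^2\int_{\R^3\times\Sp^2}((v-v_*)\cdot\omega)_+\,g(x,v')\,h(x-a\omega,v_*')\dd v_*\dd\omega,\\
\nu[h](x,v)&=a^2\int_{\R^3\times\Sp^2}((v-v_*)\cdot\omega)_+\,h(x+a\omega,v_*)\dd v_*\dd\omega .
\end{align*}
The number $a\in(0,\frac12)$ is the diameter of the spheres, and
\[
v'=v-((v-v_*)\cdot\omega)\,\omega,\qquad v_*'=v_*+((v-v_*)\cdot\omega)\,\omega .
\]
The total mass $M=\iint f\dd x\dd v$ represents the number of spheres, so the volume fraction is $\frac\pi6a^3M$. A sphere moves freely until it touches another one, and the two then exchange the normal components of their velocities. This happens at the rate $\nu[f]$, which is proportional to the density of partners at distance $a$.

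\medskip
We obtain three results.
\begin{itemize}
\item[\textbf{(i)}] \textbf{Global well-posedness and a uniform bound on the collision rate.}\\
The integral of $\nu[f]$ along a straight trajectory is controlled by the mass, energy and entropy alone.
\item[\textbf{(ii)}] \textbf{Uniform moments and strong convergence to the steady states, at every density.}\\
This comes from a matching lower bound on the rate at which fast particles are slowed down.
\item[\textbf{(iii)}] \textbf{Exponential convergence to the global Maxwellian.}\\
This holds whenever the uniform density is the only equilibrium and is linearly stable, and in particular for all volume fractions up to $\frac15$.
\end{itemize}

We share an emphasis on time-uniform bounds for the collision rate with the work of Evans, Morris and Yolda\c{s} \cite{EMY} on the equation $\partial_tf+v\cdot\nabla_xf=\rho^\alpha(\rho\Mx-f)$, where $\rho=\int f\dd v$ and $\Mx$ is the standard Gaussian. They trap the density dependent rate between two constants for all time. After that, linear hypocoercivity \cite{DMS} applies to large solutions. Their two bounds follow from a maximum principle, which \eqref{eq:enskog} does not have. Our observation is that it is enough to trap the rate \emph{after integration along characteristics}. For \eqref{eq:enskog} this integral is essentially the mass in the region swept out by a moving sphere, and the mass of a region can be controlled by the entropy.

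\paragraph{Outline of paper.}
The rest of this section describes the model, some open questions and the earlier literature. Section~\ref{sec:main} contains the statements and a basic estimate on the number of collisions. We prove (i) in Section~\ref{sec:wp}, (ii) in Section~\ref{sec:long} and (iii) in Section~\ref{sec:exp}.

\subsection{The model}

\paragraph{The kinetic equation.}
Enskog \cite{Enskog} adapted the Boltzmann equation to dense gases in two ways. He placed the colliding particles at distance $a$, and he multiplied the kernel by a pair correlation factor. Equation \eqref{eq:enskog} is the case in which this factor is one. The hard sphere Boltzmann equation arises from it as $a\to0$ with $Ma^2$ fixed. Mass, momentum and kinetic energy are conserved, although collisions move the last two over a distance $a$.

\paragraph{The equilibria.}
Let $B$ be the ball of radius $a$ centred at the origin. The $H$-theorem, which goes back to R\'esibois \cite{Resibois}, involves the functional
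\[
\mathcal H(f)=\iint f\log f\dd x\dd v+\frac12\int\rho\,(\one_B*\rho)\dd x .
\]
Its dissipation vanishes on the functions $\rho(x)\Mx(v)$, where $\Mx(v)=(2\pi)^{-3/2}e^{-|v|^2/2}$. For such a function one has $Q(f,f)=-f\,v\cdot\nabla(\one_B*\rho)$. It is therefore a steady state when $\rho$ belongs to
\[
\mathcal E=\Big\{\rho\in C(\T^3):\ \rho>0,\ \int\rho\dd x=M,\ \log\rho+\one_B*\rho\ \text{ is constant}\Big\}.
\]
The constant $M$ always lies in $\mathcal E$. Since the Fourier transform of $\one_B$ changes sign, one expects non-uniform equilibria at high density. A theorem on convergence to the uniform state must exclude them.

\subsection{Motivations and open questions}

Our aim is to follow a classical three-dimensional gas with binary collisions from arbitrary data all the way to equilibrium, without truncating or smoothing the hard sphere kernel. We leave the following questions open.
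\begin{itemize}
\item \textbf{Explicit constants.} Two steps use compactness. We identify what the constants depend on, but we do not compute them.
\item \textbf{The Boltzmann limit.} Our bounds are not uniform as $a\to0$, and they give no information on the Boltzmann equation itself.
\item \textbf{Dense regimes.} When $\mathcal E$ has several elements, we do not show that the solution selects one of them. Nor do we treat density dependent correlation factors.
\end{itemize}

\subsection{State of the art}

Cercignani \cite{Cercignani} constructed global solutions of the Enskog equation for small $L^1$ data. For large data and a constant correlation factor, Arkeryd \cite{Arkeryd90} proved existence and uniqueness in the whole space when all velocity moments are finite, and in a periodic box when velocities are bounded. Arkeryd and Cercignani \cite{AC} obtained existence in a box for data with finite mass, energy and entropy, by compactness. Related existence theorems are in \cite{Polewczak,EP}. The work closest to Section~\ref{sec:wp} is \cite{Arkeryd90}. From it and from \cite{Cercignani} we take the change of variables \eqref{eq:area}, the norm $\iint\sup_t|f(t,x+tv,v)|$, and the use of entropy to gain smallness. What we add is a decomposition into flights whose duration depends on the velocity. It deals with fast particles, which wind around the torus many times. We know of no earlier time-uniform bound on moments above the energy, and no rate of convergence, for large solutions of \eqref{eq:enskog} on the torus.

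\paragraph{Convergence rates far from equilibrium.}
For the Boltzmann equation, Desvillettes and Villani \cite{DV} proved decay faster than any power, assuming uniform smoothness, moment and lower bounds. Gualdani, Mischler and Mouhot \cite{GMM} made the rate exponential under bounds of the same kind. Lee \cite{Lee} recently removed the smoothness hypothesis, but still assumes pointwise upper and lower bounds for all time or, for the BGK model, a bounded density. The large amplitude theory, see \cite{BKLY} and the references there, needs a small relative entropy. Joining a qualitative convergence theorem to stability in weighted $L^1$, as we do, is the method of Arkeryd \cite{Arkeryd88} for the spatially homogeneous Boltzmann equation.

\section{Preliminary and main results}\label{sec:main}

\subsection{Main results}

We write $\jp v=(1+|v|^2)^{1/2}$ and denote by $L^1_k$ the space with norm $\|g\|_k=\iint\jp v^k|g|\dd x\dd v$. We set $\Tr=\partial_t+v\cdot\nabla_x$ and $g^\#(t,x,v)=g(t,x+tv,v)$. For a compact interval $I$, let
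\[
\mathcal X_k(I)=\big\{g\in C(I;L^1_k)\cap L^1(I;L^1_{k+1}):\ \Tr g\in L^1(I;L^1_k)\big\}.
\]
We always use the representative for which $g^\#$ is absolutely continuous in $t$. A \emph{solution} is a nonnegative function that belongs to $\mathcal X_3$ on compact time intervals and satisfies \eqref{eq:enskog}. By Lemma~\ref{lem:flights} below, its gain and loss terms are integrable, so no renormalisation is involved.

The equation is invariant under Galilean transformations and under a joint rescaling of time and velocity. Without loss of generality we thus consider data with
\begin{equation}\label{eq:data}
f_{\rm in}\ge0,\qquad \|f_{\rm in}\|_4<\infty,\qquad \iint(1,v,|v|^2)f_{\rm in}=(M,0,3M),\qquad \iint f_{\rm in}\log^+f_{\rm in}\le A,
\end{equation}
where $M>0$ and $A>0$ are arbitrary.

\begin{thm}[Well-posedness, bound on the collision rate]\label{thm:wp}
Under \eqref{eq:data}, Equation \eqref{eq:enskog} has a unique global solution. It conserves mass, momentum and energy, and
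\begin{equation}\label{eq:H}
\mathcal H(f(t))+\int_0^tD(f(s))\dd s\le\mathcal H(f_{\rm in}),
\end{equation}
where $D\ge0$ is defined in \eqref{eq:D}. There is $C=C(a,M,A)$ such that, for all $0\le s\le t$ and all $(x,v)$,
\begin{align}
\int_s^t\nu[f](r,x+rv,v)\dd r&\le C\big(1+\jp v(t-s)\big),\label{eq:rate}\\
\|f(t)\|_k&\le Ce^{C(t-s)}\|f(s)\|_k\qquad(k=3,4).\label{eq:mom}
\end{align}
\end{thm}

\begin{thm}[Long-time behaviour]\label{thm:long}
Under \eqref{eq:data}, the solution satisfies
\[
\sup_{t\ge0}\|f(t)\|_4<\infty\qquad\text{and}\qquad\lim_{t\to\infty}\ \inf_{\rho\in\mathcal E}\|f(t)-\rho\Mx\|_3=0 .
\]
\end{thm}

\begin{thm}[Exponential relaxation]\label{thm:exp}
Suppose that $\frac\pi6a^3M\le\frac15$ or, more generally, that
\begin{equation}\label{eq:static}
\mathcal E=\{M\}\qquad\text{and}\qquad1+M\widehat{\one_B}(\xi)>0\ \text{ for all }\xi\in2\pi\Z^3,
\end{equation}
where $\widehat{\one_B}(\xi)=\int_Be^{-i\xi\cdot x}\dd x$. Then there are $\gamma=\gamma(a,M)>0$ and $C=C(a,M,A)$ such that every solution with data \eqref{eq:data} satisfies
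\[
\|f(t)-M\Mx\|_3\le C\,\|f_{\rm in}\|_3\,e^{-\gamma t}\qquad(t\ge0).
\]
\end{thm}

\begin{remark}
Condition \eqref{eq:static} involves only $a$ and $M$. Its first half is necessary for the conclusion, since any other element of $\mathcal E$ gives a steady solution.
\end{remark}

\subsection{Preliminary results on the collision operator}

We use the abbreviations
\[
g=g(x,v),\qquad g_*=g(x+a\omega,v_*),\qquad g'=g(x,v'),\qquad g_*'=g(x+a\omega,v_*'),
\]
and $\Delta g=g'+g_*'-g-g_*$. With $w=v-v_*$, let $\mathrm d\Gamma=a^2(w\cdot\omega)_+\dd x\dd v\dd v_*\dd\omega$. We write $\bar\Gamma$ and $\bar\nu$ when $(w\cdot\omega)_+$ is replaced by $|w\cdot\omega|$. For fixed $\omega$, the map $(v,v_*)\mapsto(v',v_*')$ is a measure preserving involution which reverses the sign of $w\cdot\omega$. The map $(x,v,v_*,\omega)\mapsto(x+a\omega,v_*,v,-\omega)$ preserves $\Gamma$. Hence
\begin{equation}\label{eq:weak}
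\iint Q(g,h)\phi=\int gh_*(\phi'-\phi)\dd\Gamma,\qquad
\iint\big(Q(g,h)+Q(h,g)\big)\phi=\int gh_*\,\Delta\phi\dd\Gamma .
\end{equation}
In particular $\int Q(g,h)\dd v=0$, and solutions conserve mass, momentum and energy. We set
\begin{equation}\label{eq:D}
D(f)=\frac12\int\Big(\sqrt{ff_*}-\sqrt{f'f_*'}\Big)^2\dd\Gamma .
\end{equation}

We call $t$ a \emph{contact time} of $(x,v)$ and $(y,v_*)$ if $\dist(x+tv,y+tv_*)=a$ on $\T^3$. The map $(t,\omega)\mapsto y=x+tw+a\omega$ has Jacobian $a^2|w\cdot\omega|$. For $h\ge0$, the area formula therefore gives
\begin{equation}\label{eq:area}
\int_J\bar\nu[h]^\#(t,x,v)\dd t=\iint\ \sum_{\text{contact times }t\in J}h^\#(t,y,v_*)\dd y\dd v_* .
\end{equation}
The identity persists if the same restriction on $(v_*,\omega)$ is imposed on both sides. Contacts with $w\cdot\omega>0$ are those at which the distance is decreasing.

Fix $I=[t_0,t_1]$ and a length $0<\ell<\frac12-a$. We define
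\begin{gather*}
\Cc(g,h)=\int_I\int|g|\,|h_*|\dd\bar\Gamma\dd t,\qquad
\sigma(g)=\sup_{x}\iint_{|\dist(x,y)-a|\le2\ell}|g(t_0,y,v)|\dd y\dd v,\\
P(g)=\int_I\big(\ell^{-1}\|g\|_1+\|\Tr g\|_0\big)\dd t,\qquad N(g)=\|g(t_0)\|_0+P(g),\qquad N_k(g)=N(\jp v^kg).
\end{gather*}
The form $\Cc$ is symmetric, $\sigma+P\le N$, and $\sup_I\|g\|_k\le N_k(g)$. For $0\le k\le4$ we have $\jp{v'}^k\le2\jp v^k+2\jp{v_*}^k$, so that
\begin{equation}\label{eq:Qk}
\int_I\|Q(g,h)\|_0\le2\,\Cc(g,h),\qquad \int_I\|Q(g,h)\|_k\le3\,\Cc(\jp v^kg,h)+2\,\Cc(g,\jp v^kh).
\end{equation}

\begin{lem}\label{lem:flights}
Let $g,h\in\mathcal X_0(I)$. For every $(x,v)$ and every interval $J\subset I$ with $|J|\le\ell/\jp v$,
\begin{equation}\label{eq:line}
\int_J\bar\nu[|h|]^\#(t,x,v)\dd t\le2\big(\sigma(h)+P(h)\big).
\end{equation}
Moreover,
\begin{equation}\label{eq:bil}
\Cc(g,h)\le2N(g)\sigma(h)+2\big(\sigma(g)+P(g)\big)P(h)\le2N(g)\big(\sigma(h)+P(h)\big).
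\end{equation}
\end{lem}

\begin{proof}
A \emph{flight} is a piece of trajectory $t\mapsto x+tv$ of duration at most $\ell/\jp v$. It stays within distance $\ell$ of its starting point. While two flights with different velocities coexist, their relative position describes a segment of length at most $2\ell<1-2a$. This segment meets at most one periodic copy of $\overline B$, so the two flights have at most two contacts.

Put $d=\ell/\jp{v_*}$. For almost every $(y,v_*)$ and all $t\in I$,
\begin{equation}\label{eq:dom}
|h^\#(t)|\le\one_{\{t-t_0\le d\}}|h^\#(t_0)|+\int_I\one_{\{0\le t-s\le d\}}\big(d^{-1}|h^\#(s)|+|(\Tr h)^\#(s)|\big)\dd s .
\end{equation}
If $t-t_0\le d$, this follows by integrating $\partial_sh^\#$ from $t_0$. Otherwise we integrate from $s$ and average over $s\in[t-d,t]$. Thus $|h|$ lies below a superposition of flights. Those in the first term start at time $t_0$ with density $|h(t_0)|$. Those in the second term have total mass $P(h)$.

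Take a flight starting at a point $x_0$. A flight of the first kind can touch it only if its starting point $y_0$ satisfies $|\dist(x_0,y_0)-a|\le2\ell$. Inserting \eqref{eq:dom} in \eqref{eq:area} now gives \eqref{eq:line}.

By \eqref{eq:area}, $\Cc(g,h)$ is the integral, over pairs of trajectories, of the sum of $|g^\#||h^\#|$ at their contact times. We apply \eqref{eq:dom} to both functions. The flights of $g$ have total mass $N(g)$, and each receives at most $2\sigma(h)$ from the flights of $h$ of the first kind. Each flight of $h$ of the second kind receives at most $2(\sigma(g)+P(g))$ from the flights of $g$. This is \eqref{eq:bil}.
\end{proof}

\begin{lem}\label{lem:pot}
Let $g\in\mathcal X_0(I)$ be complex valued, with $\int\Tr g\dd v=0$ and $\rho_g=\int g\dd v$. Then
\[
\frac{\mathrm d}{\mathrm dt}\int\rho_g\,(\one_B*\overline{\rho_g})\dd x=a^2\int(w\cdot\omega)\,g\,\overline{g_*}\dd x\dd v\dd v_*\dd\omega=\int\big(g\,\overline{g_*}-g'\,\overline{g_*'}\big)\dd\Gamma .
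\]
\end{lem}

\begin{proof}
The function $t\mapsto\one_{\{\dist(x+tv,y+tv_*)<a\}}\,g^\#(t,x,v)\overline{g^\#(t,y,v_*)}$ is absolutely continuous between contact times. At a contact the indicator jumps by the sign of $w\cdot\omega$. We integrate over $(x,v,y,v_*)$. The absolutely continuous part contributes zero because $\int\Tr g\dd v=0$. The jumps are summable by \eqref{eq:bil}, and \eqref{eq:area} turns them into the middle expression. The last equality follows from the involution $(v,v_*)\mapsto(v',v_*')$.
\end{proof}

\section{Well-posedness}\label{sec:wp}

We begin with a truncated problem. For $\Lambda\in[1,\infty]$, let $Q_\Lambda$, $Q^+_\Lambda$ and $\nu_\Lambda$ be obtained by inserting $\chi=\one_{\{|v|^2+|v_*|^2\le\Lambda^2\}}$ in the collision integrals, and consider
\begin{equation}\label{eq:trunc}
\Tr f=Q_\Lambda(f,f).
\end{equation}
Formula \eqref{eq:weak} holds with $\chi\dd\Gamma$, and \eqref{eq:Qk} is unchanged.

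\begin{lem}\label{lem:apriori}
There are $\ell,\tau,C>0$, depending only on $a,M,A$, with the following property. Let $|I|\le\tau$, let $\Lambda\in[1,\infty]$, and let $0\le f\in\mathcal X_3(I)$ solve \eqref{eq:trunc} with $f(t_0)$ satisfying \eqref{eq:data}. Then
\begin{equation}\label{eq:apriori}
\sigma(f)+P(f)\le\frac1{100},\qquad N_k(f)\le2\|f(t_0)\|_k+\frac2\ell\int_I\|f\|_{k+1}\dd t\quad(0\le k\le3).
\end{equation}
If $\Lambda<\infty$, then also $\sup_I\|f\|_k\le C\|f(t_0)\|_k$ for $k=3,4$.
\end{lem}

\begin{proof}
The shell in the definition of $\sigma$ has volume at most $C\ell$. Separating the sets $\{|v|>R\}$ and $\{f(t_0)>m\}$, we find
\[
\sigma(f)\le C\ell R^3m+3MR^{-2}+A/\log m\qquad(R,m>1).
\]
We can therefore fix $\ell$ so that $\sigma(f)\le10^{-4}/(1+M)$. We then fix $\tau\le1$ so that $4M\tau/\ell\le10^{-3}$. Since $\|f(t)\|_1\le\|f(t)\|_2=4M$, the first inequalities in \eqref{eq:Qk} and \eqref{eq:bil} give
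\[
P\le10^{-3}+4\big(M\sigma+2\sigma P+P^2\big).
\]
The right side is smaller than $\frac1{200}$ when $P\le\frac1{200}$. As a function of $t_1$, $P$ is continuous and vanishes at $t_0$. Hence $P<\frac1{200}$, which proves the first bound.

Now \eqref{eq:Qk} and \eqref{eq:bil} give $\int_I\|\Tr f\|_k\le5\,\Cc(\jp v^kf,f)\le\frac1{10}N_k(f)$. This proves the second bound. In particular $N_1(f)\le C$.

For $k=3,4$, conservation of energy in a collision gives $\jp{v'}^k+\jp{v_*'}^k\le(\jp v+\jp{v_*})^k$, and so
\begin{equation}\label{eq:povzner}
\Delta\jp v^k\le C\big(\jp v^{k-1}\jp{v_*}+\jp v\jp{v_*}^{k-1}\big).
\end{equation}
If $\Lambda<\infty$ we may test the equation with $\jp v^k$. Working on $[t_0,t]$, we get
\[
\|f(t)\|_k\le\|f(t_0)\|_k+CN_{k-1}(f)N_1(f)\le C\|f(t_0)\|_k+C\int_{t_0}^t\|f\|_k\dd s,
\]
and Gr\"onwall's lemma finishes the proof.
\end{proof}

\begin{prp}\label{prp:trunc}
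Let $\Lambda<\infty$ and assume \eqref{eq:data}. Then \eqref{eq:trunc} has a solution $0\le f\in\mathcal X_3([0,\tau])$ with datum $f_{\rm in}$, and for $t\le\tau$,
\begin{equation}\label{eq:Htrunc}
\mathcal H(f(t))+\frac12\int_0^t\!\int\chi\Big(\sqrt{ff_*}-\sqrt{f'f_*'}\Big)^2\dd\Gamma\dd s\le\mathcal H(f_{\rm in})+\frac{C(a,M,A)}\Lambda .
\end{equation}
\end{prp}

\begin{proof}
\emph{Existence.} Take $0<\ell'\le\ell$ and $J=[0,\ell'/\jp\Lambda]$, and set $[u]=\iint\sup_J|u^\#|\dd x\dd v$. Let $f^0$ be the free flow of $f_{\rm in}$, and let $\sigma'$ be $\sigma(f^0)$ computed with $\ell'$. Then $\sigma'\to0$ as $\ell'\to0$. On $J$, a trajectory with $|v|\le\Lambda$ is a single flight. As in Lemma~\ref{lem:flights}, the part of $\Cc(g,h)$ with $\chi=1$ is therefore at most $2[g][h]$, and at most $2\sigma'[g]$ if $h=f^0$. Consider the map $u\mapsto\tilde u$ given by
\[
\tilde u^\#(t)=\int_0^t\big(Q_\Lambda^+(|f|,|f|)-f\nu_\Lambda[|f|]\big)^\#\dd s,\qquad f=f^0+u .
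\]
On the ball $[u]\le r$ we have $[\tilde u]\le4(M\sigma'+2\sigma'r+r^2)$, and the Lipschitz constant is at most $8(\sigma'+r)$. For $r=\frac1{32}$ and $\ell'$ small there is a fixed point. Using the integrating factor $\exp\int\nu_\Lambda[|f|]^\#$, we see that $f\ge0$, so $f$ solves \eqref{eq:trunc}. It belongs to $\mathcal X_3$ because $\Tr f$ vanishes for $|v|>\Lambda$.

Within $[0,\tau]$, Lemma~\ref{lem:apriori} bounds $\int\|\Tr f\|_0\dd t$ as long as the solution exists. So $f(t)$ has a limit in $L^1_4$ at the end of its interval of existence, and the construction can be restarted. The solution thus reaches time $\tau$.

\emph{Integrability of the entropy production.} Let $J\subset[0,\tau]$ have length at most $\ell/\jp\Lambda$, and suppose that the entropy is finite at its left end. In this step integrals are restricted to $|v|\le\Lambda$, and constants may depend on $\Lambda$ and $f$. For $m>1$ put
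\[
\phi=\log(1+\min\{f,m\}),\qquad\beta=\int_0^f\log(1+\min\{r,m\})\dd r,
\]
so that $f\phi-f\le\beta\le f\phi$. We have
\[
ff_*(\phi'+\phi_*')\le2ff_*(\phi+\phi_*)+(1+f')(1+f_*').
\]
This is clear if $\max\{f,f_*\}\ge m$. Otherwise it follows from $p\log q\le p\log p+q$ with $p=ff_*$ and $q=(1+f')(1+f_*')$. The last term is integrable for $\chi\dd\Gamma\dd t$ by \eqref{eq:bil}. Since $\int_J\nu[f]^\#\le\frac1{50}$ by \eqref{eq:line}, we obtain
\[
\int_J\iint Q_\Lambda^+(f,f)\phi\le C+2\int_J\iint f\nu_\Lambda[f]\phi\le C+\frac1{25}[\beta].
\]
The equation also gives $[\beta]\le C+\int_J\iint Q^+_\Lambda(f,f)\phi$. The constants do not depend on $m$, and $[\beta]$ is finite. Letting $m\to\infty$, we conclude that the entropy stays finite on $J$ and that the gain and loss terms are integrable against $\log(1+f)$. Finitely many such intervals cover $[0,\tau]$.

\emph{The entropy inequality.} We may now test with $\log(f+\varepsilon)$. Write $F=ff_*$, $F'=f'f_*'$ and $F'_\varepsilon=(f'+\varepsilon)(f_*'+\varepsilon)$. From $\log y\le2(\sqrt y-1)$ we get
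\[
F\,\Delta\log(f+\varepsilon)\le F\log(F_\varepsilon'/F)\le F'_\varepsilon-F-\big(\sqrt F-\sqrt{F_\varepsilon'}\big)^2 .
\]
We integrate against $\frac12\chi\dd\Gamma\dd s$ and let $\varepsilon\to0$. The entropy carried by $|v|>\Lambda$ is constant. Adding one half of the identity in Lemma~\ref{lem:pot} leaves the remainder
\[
\frac12\int_0^t\!\int(1-\chi)(F-F')\dd\Gamma\dd s\le\frac C\Lambda\,\Cc(\jp vf,f)\le\frac C\Lambda N_1(f).
\]
This is \eqref{eq:Htrunc}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:wp}]
Let $f_1,f_2\in\mathcal X_3([0,\tau])$ be nonnegative solutions of \eqref{eq:trunc} with datum $f_{\rm in}$ and parameters $\Lambda_1\le\Lambda_2\le\infty$. Put $g=f_1-f_2$ and $h=\frac12(f_1+f_2)$. Then
\[
\Tr g=Q_{\Lambda_1}(g,h)+Q_{\Lambda_1}(h,g)+E,\qquad E=(Q_{\Lambda_1}-Q_{\Lambda_2})(f_2,f_2).
\]
Only collisions with $|v|^2+|v_*|^2>\Lambda_1^2$ enter $E$, so $e:=\int_0^\tau\|E\|_2\dd t\le CN_3(f_2)/\Lambda_1$. We work on $[0,t]$. By \eqref{eq:bil} and \eqref{eq:apriori} we have $4\,\Cc(g,h)\le\frac8{100}N(g)$, whence
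\[
N(g)\le\frac2\ell\int_0^t\|g\|_1\dd s+2e .
\]
Next we use the cancellation familiar from the homogeneous theory \cite{DiBlasio}. For $\phi=\operatorname{sign}(g)\jp v^2$, conservation of energy gives $g\,\Delta\phi\le2|g|\jp{v_*}^2$. Therefore
\[
\|g(t)\|_2\le2\,\Cc(g,\jp v^2h)+e\le4N(g)N_2(h)+e .
\]
Gr\"onwall's lemma yields $\sup_t\|g\|_2+N(g)\le Ce$, where $C$ also depends on $N_2(h)$.

For $\Lambda_1=\Lambda_2=\infty$ this is uniqueness on $[0,\tau]$. For the solutions $f_\Lambda$ of Proposition~\ref{prp:trunc}, Lemma~\ref{lem:apriori} bounds $N_3(f_\Lambda)$ uniformly. They are thus a Cauchy family in $C([0,\tau];L^1_2)$ and for the norm $N$ as $\Lambda\to\infty$. Let $f$ be the limit. By \eqref{eq:bil} the products $f_\Lambda f_{\Lambda*}$ converge in $L^1(\mathrm d\bar\Gamma\dd t)$, so $f$ satisfies \eqref{eq:enskog}. Fatou's lemma shows that $f\in\mathcal X_3$ and that $\sup_t\|f\|_k\le C\|f_{\rm in}\|_k$ for $k=3,4$. Lower semicontinuity in \eqref{eq:Htrunc} gives \eqref{eq:H}.

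The interaction term in $\mathcal H$ lies in $[0,M^2/2]$, and $\iint f\log^-f\le\|f\|_2+C$. So \eqref{eq:H} implies
\begin{equation}\label{eq:unif}
\iint f(t)\log^+f(t)\dd x\dd v+\int_0^tD(f)\dd s\le A'=A'(a,M,A).
\end{equation}
From now on $\ell$ and $\tau$ are those associated with $A'$. We repeat the construction on consecutive intervals of length $\tau$. The inequalities \eqref{eq:H} add up, so $A'$ never changes and the solution is global. By uniqueness the local bounds hold from every starting time, which gives \eqref{eq:mom}. Finally, by \eqref{eq:line} and \eqref{eq:apriori}, each time interval of length at most $\min\{\tau,\ell/\jp v\}$ contributes at most $\frac1{50}$ to the integral in \eqref{eq:rate}.
\end{proof}

Dropping the gain term and using \eqref{eq:rate}, we obtain an inequality that we use repeatedly:
\begin{equation}\label{eq:harnack}
f^\#(t,x,v)\ge e^{-C(1+\jp v(t-s))}f^\#(s,x,v)\qquad(s\le t).
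\end{equation}

\section{Long-time behaviour}\label{sec:long}

In this section, solutions are those of Theorem~\ref{thm:wp}, with fixed $a,M,A$, or their translates in time.

\subsection{A lower bound on the collision rate}

If slow particles are present in every small ball, then fast particles collide at a rate comparable to their speed. This produces moments, as it does for the homogeneous equation \cite{Desvillettes}.

\begin{lem}\label{lem:lower}
Suppose that, for some $c_0>0$,
\begin{equation}\label{eq:balls}
\int_{\dist(x,y)<a/20}\int_{|v|\le1}f(t,x,v)\dd v\dd x\ge c_0\qquad\text{for all }y\in\T^3,\ t\in[0,1].
\end{equation}
Then $\|f(2)\|_4\le C(a,M,A,c_0)$.
\end{lem}

\begin{proof}
Write $e=v/|v|$. Call a collision \emph{good} if $|v|\ge V$, $|v_*|\le1$ and $\frac12\le e\cdot\omega\le\frac{19}{20}$. With $\cos\vartheta=e\cdot\omega$, a good collision satisfies
\[
\jp{v'}^3+\jp{v_*'}^3\le(\sin^3\vartheta+\cos^3\vartheta)|v|^3+C|v|^2\le\tfrac{19}{20}|v|^3+C|v|^2 .
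\]
We fix $V\ge20$ so large that $\Delta\jp v^3\le-\frac1{40}\jp v^3$ for good collisions. Let $\nu_{\rm g}$ be their contribution to $\nu[f]$. For $s\in[0,1]$ we test the equation with $\jp v^3$ on $[s,2]$ and use \eqref{eq:povzner} for the other collisions. We split $[s,2]$ into intervals of length at most $\tau$. On each of them \eqref{eq:bil}, \eqref{eq:apriori} and \eqref{eq:mom} give $\Cc(\jp v^2f,\jp vf)\le2N_2(f)N_1(f)\le C\|f(s)\|_3$. Hence
\begin{equation}\label{eq:goodcount}
\int_s^2\iint\jp v^3f\,\nu_{\rm g}\le C\|f(s)\|_3 .
\end{equation}

Consider a particle with $|v|\ge V$ that is at $x_0$ at time $r\in[0,1]$, and follow it in $\R^3$ during $J=[r,r+a/|v|]$. Choose a unit vector $e^\perp\perp e$ and put $y=x_0+\frac32ae+\frac12ae^\perp$. A partner with $|v_*|\le1$ that starts within $a/20$ of $y$ stays within $a/10$ of $y$. Its distance to the particle exceeds $a$ at the start of $J$ and is less than $a$ at the end. At the contact it lies ahead of the particle, with transverse offset in $[\frac25a,\frac35a]$. So $e\cdot\omega\in[0.8,0.92]$, and the collision is good. By \eqref{eq:area}, \eqref{eq:harnack} and \eqref{eq:balls}, we obtain the counterpart of \eqref{eq:rate},
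\[
\int_r^{r+a/|v|}\nu_{\rm g}^\#(t,x,v)\dd t\ge c>0\qquad(x\in\T^3,\ |v|\ge V,\ r\in[0,1]).
\]
Applying \eqref{eq:harnack} to the fast particle gives $f^\#(r)\le C\int_J(f\nu_{\rm g})^\#\dd t$. We multiply by $\jp v^4$ and integrate over $x$, over $|v|\ge V$ and over $r\in[s,1]$. The integration in $r$ gains a factor $a/|v|$. With \eqref{eq:goodcount} and $\|f\|_3\ge M$, this yields
\[
z(s):=\int_s^1\|f(r)\|_4\dd r\le C\|f(s)\|_3\le C\big(4M\|f(s)\|_4\big)^{1/2}.
\]
Thus $z'\le-cz^2$, and $z(\frac12)\le C$ whatever the value of $z(0)$. So $\|f(r)\|_4\le C$ for some $r\in[\frac12,1]$, and \eqref{eq:mom} concludes the proof.
\end{proof}

\subsection{Solutions with small dissipation}

We need a variant of the characterisation of Gaussians by independence \cite{Kac}.

\begin{lem}\label{lem:gauss}
Let $p$ be a probability density on $\R^3$ with finite second moment. Suppose that, for all $\omega$ in a subset of $\Sp^2$ of positive measure, $v\cdot\omega$ and $v-(v\cdot\omega)\omega$ are independent under $p$. Then $p$ is an isotropic Gaussian.
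\end{lem}

\begin{proof}
On the largest ball centred at $0$ in which $\hat p$ has no zero, $\psi=\log\hat p$ is $C^2$. By independence, $\psi$ is a function of $\xi\cdot\omega$ plus a function of $\xi-(\xi\cdot\omega)\omega$. So each such $\omega$ is an eigenvector of the Hessian of $\psi$ at every point. The unit eigenvectors of a non-scalar matrix form a null set, hence $\partial_i\partial_j\psi=c(\xi)\delta_{ij}$. For $i\ne j$ we get $\partial_ic=\partial_j\partial_i\partial_j\psi=0$ in distributions, so $c$ is constant. Then $\hat p$ does not vanish on the boundary of the ball, which must be all of $\R^3$.
\end{proof}

\begin{prp}\label{prp:compact}
Let $f_n$ be solutions defined on $[-n,n]$ with $\int_{-n}^nD(f_n)\dd t\to0$. Along a subsequence, $\|f_n(0)\|_4$ is bounded and $f_n(0)\to\rho\Mx$ in $L^1_3$ for some $\rho\in\mathcal E$.
\end{prp}

\begin{proof}
\emph{Step 1: the weak limit.} Fix $T>0$. We claim that $F_n=f_nf_{n*}$ is weakly relatively compact in $L^1(\mathrm d\bar\Gamma\dd t)$ on $[-T,T]$. Large velocities contribute uniformly little, because $\Cc(\jp vf_n,f_n)\le C_T$ by \eqref{eq:bil} and \eqref{eq:apriori}. For $|v|\le R$, \eqref{eq:harnack} gives $f_n^\#(t)\le C_{R,T}f_n^\#(T)$. By \eqref{eq:unif}, $f_n^\#(T)$ is the sum of a function bounded by $m$ and a function of mass at most $A'/\log m$. The product of the bounded parts is bounded. The other products have integral at most $C_{R,T}/\log m$ by \eqref{eq:area}. The claim follows from the Dunford--Pettis theorem.

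Consequently $\Tr f_n$ is weakly relatively compact in $L^1$, and the maps $t\mapsto f_n^\#(t)\in L^1$ are equicontinuous. By \eqref{eq:unif} and the energy bound, their values lie in a fixed weakly compact set. Along a subsequence, $f_n(t)\rightharpoonup f(t)$ in $L^1$, locally uniformly in $t\in\R$. The limit has mass $M$, momentum $0$ and energy $\iint|v|^2f\le3M$. It inherits the entropy bound and \eqref{eq:harnack}.

We now use the averaging lemma \cite{GLPS,DL}: if $f_n$ and $\Tr f_n$ are weakly relatively compact in $L^1$, then $\int f_n\psi(v)\dd v$ is relatively compact in $L^1_{t,x}$ for each $\psi\in C_c(\R^3)$. We test $F_n$ against bounded functions $\psi_1(t,x,v,\omega)\psi(v_*)$ with compact support in $\{w\cdot\omega\ne0\}$. By Egorov's theorem, along a subsequence the average in $v_*$ converges uniformly and boundedly outside an arbitrarily small set of $(t,x,\omega)$. This identifies the weak limit of $F_n$ as $ff_*$. So $f$ satisfies \eqref{eq:enskog} in distributions. By the Cauchy--Schwarz inequality,
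\begin{equation}\label{eq:defect}
\int_{-T}^T\int|f_nf_{n*}-f_n'f_{n*}'|\dd\Gamma\dd t\le C_T\Big(\int_{-T}^TD(f_n)\dd t\Big)^{1/2}\longrightarrow0 .
\end{equation}
It follows that
\begin{equation}\label{eq:balance}
ff_*=f'f_*'\quad\text{almost everywhere},
\end{equation}
first for $w\cdot\omega>0$, and then for both signs by the collision involution.

\emph{Step 2: the limit is a steady state.} Let $\rho=\int f\dd v$. Take $(t,x,\omega)$, outside a null set, with $\rho(t,x)\rho(t,x+a\omega)>0$. A collision exchanges $v\cdot\omega$ and $v_*\cdot\omega$ and does nothing else. Integrating \eqref{eq:balance} in $v_*$ therefore shows two things about the normalised velocity distributions:
\begin{itemize}
\item[(a)] at $x$, the components $v\cdot\omega$ and $v-(v\cdot\omega)\omega$ are independent;
\item[(b)] the law of $v\cdot\omega$ is the same at $x$ and at $x+a\omega$.
\end{itemize}

We first exclude vacuum. By the mass, energy and entropy bounds, there are $R,c>0$ such that $\{f(s)>0,\ |v|\le R\}$ has measure at least $c$ for every $s$. For almost every relative velocity, the relative trajectory is dense in $\T^3$. So there is $T_1$ such that the pairs with $|v|,|v_*|\le R$ that have no contact during a time $T_1$ form a set of measure less than $c^2$. By \eqref{eq:harnack} and \eqref{eq:area}, $\int_s^{s+T_1}\!\int ff_*\dd\bar\Gamma\dd t>0$ for every $s$.

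By (a) and Lemma~\ref{lem:gauss}, there are then arbitrarily negative times $s$ at which $f(s,x,\cdot)$ is a nonzero Maxwellian for a set of $x$ of positive measure. At such a time $f(s)\ge c'>0$ on $G\times[-\frac12,\frac12]^3$, with $|G|>0$. For $t\ge s+1$ the map $v\mapsto x-(t-s)v$ sends the cube onto $\T^3$, and \eqref{eq:harnack} gives $\operatorname{ess\,inf}_x\rho(t,x)>0$. This lower bound thus holds for every $t\in\R$.

Hence $f$ is a local Maxwellian for almost every $t$, with mean velocity $u(t,\cdot)\in L^2$ and temperature $\theta(t,\cdot)\in L^1$. By (b), their Fourier coefficients satisfy
\[
(e^{ia\xi\cdot\omega}-1)\,\hat\theta(t,\xi)=0,\qquad(e^{ia\xi\cdot\omega}-1)\,\hat u(t,\xi)\cdot\omega=0\qquad\text{for almost every }\omega .
\]
So $u$ and $\theta$ do not depend on $x$, and $u=0$ because the momentum vanishes. Changing $\omega$ to $-\omega$ in the gain term and using \eqref{eq:balance}, we find
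\begin{equation}\label{eq:force}
\Tr f=-a^2\int(w\cdot\omega)ff_*\dd v_*\dd\omega=-f\,v\cdot\nabla(\one_B*\rho).
\end{equation}
The part of this equation that is even in $v$ reads $\partial_tf=0$. The odd part reads $\nabla\rho=-\rho\nabla(\one_B*\rho)$, and the right side is integrable. Since $\rho$ is bounded below, $\log\rho+\one_B*\rho$ is constant. Thus $\rho\in\mathcal E$, and $f$ equals $\rho(x)$ times a centred Maxwellian of constant temperature $\theta\in(0,1]$.

\emph{Step 3: no energy is lost.} The limit is continuous and positive, and the weak convergence is uniform for $t\in[-2,-1]$. Covering $\T^3$ by finitely many balls of radius $a/40$, we see that $f_n(\cdot-2)$ satisfies \eqref{eq:balls} for large $n$, with a fixed $c_0$. By Lemma~\ref{lem:lower}, $\|f_n(0)\|_4$ is bounded. So the energy passes to the limit, and $\theta=1$.

\emph{Step 4: strong convergence.} We use a simple form of the smoothing property of the gain term \cite{Lions}. Write $v_*=v-r\omega+p$ with $p\perp\omega$. Then $v'=v-r\omega$ and $v_*'=v+p$. Define functions of $(t,x,v,\omega)$ by
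\[
Xg=\int_1^2g(t,x,v-r\omega)\dd r,\qquad Yg=\int_{p\perp\omega,\ |p|\le1}g(t,x+a\omega,v+p)\dd p,
\]
and let $XY$ be the composition at fixed $\omega$. Integrating \eqref{eq:defect} over these $r$ and $p$ gives
\begin{equation}\label{eq:XY}
f_n\,XYf_n-(Xf_n)(Yf_n)\to0\quad\text{in }L^1(\mathrm dt\dd x\dd v\dd\omega).
\end{equation}
Each $Z\in\{X,Y,XY\}$ is bounded on $L^1$. Up to a translation in $x$, it is a Fourier multiplier in $v$. Its symbol $m(\zeta,\omega)$ is bounded, and $\int|m(\zeta,\omega)|^2\dd\omega\to0$ as $|\zeta|\to\infty$. If $\eta_\delta$ is a mollifier in $v$, the $L^2$ operator norm of $g\mapsto Z(g-\eta_\delta*g)$ therefore tends to zero with $\delta$.

Put $g_n=f_n-f$. By the entropy bound, $g_n$ is the sum of a sequence bounded in $L^2$ and a sequence that is as small as we wish in $L^1$. By the averaging lemma, $\eta_\delta*g_n\to0$ in $L^1_{\rm loc}$ for each $\delta$. Hence $Zg_n\to0$ in $L^1_{\rm loc}$. As $XYf>0$, \eqref{eq:XY} and \eqref{eq:balance} show that $f_n\to(Xf)(Yf)/XYf=f$ locally in measure. Weak compactness turns this into convergence in $L^1([-T,T]\times\T^3\times\R^3)$. Equicontinuity gives $f_n(0)\to f$ in $L^1$, and Step 3 gives convergence in $L^1_3$.
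\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:long}]
Any sequence of times tending to infinity has a subsequence with $t_n\ge2n$. By \eqref{eq:unif}, Proposition~\ref{prp:compact} applies to $f_n=f(t_n+\cdot)$. So along a further subsequence $\|f(t_n)\|_4$ is bounded and $f(t_n)$ converges in $L^1_3$ to some $\rho\Mx$ with $\rho\in\mathcal E$. Together with \eqref{eq:mom}, this proves both claims.
\end{proof}

\section{Exponential relaxation}\label{sec:exp}

We first check the explicit range of densities.

\begin{lem}\label{lem:static}
If $\frac\pi6a^3M\le\frac15$, then \eqref{eq:static} holds.
\end{lem}

\begin{proof}
The hypothesis says that $M|B|\le\frac85$. With $r=a|\xi|$ and $j(r)=\sin r-r\cos r$, we have $\widehat{\one_B}(\xi)=3|B|\,j(r)/r^3$. On $[0,4]$, $j\ge0$, because $j'=r\sin r$ and $j(4)>0$. On $[4,5]$, $j\ge j(5)>-\frac52$. For $r\ge5$, $|j|\le\sqrt{1+r^2}$. In each case $\widehat{\one_B}\ge-|B|/8$, which gives the second condition.

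Let $\rho=\lambda e^{-\one_B*\rho}\in\mathcal E$. It is Lipschitz, and Jensen's inequality gives $\rho\le\lambda\le Me^{M|B|}$. By Parseval's identity,
\[
\frac1\lambda\int|\nabla\rho|^2\le\int\frac{|\nabla\rho|^2}\rho=-\int\nabla\rho\cdot(\one_B*\nabla\rho)\le\frac{|B|}8\int|\nabla\rho|^2 .
\]
Since $\lambda|B|\le\frac85e^{8/5}<8$, the function $\rho$ is constant.
\end{proof}

\subsection{Hypocoercivity in weighted $L^1$}

Let $\mu=M\Mx$ and $\nu_0=\nu[\mu]$, which is comparable to $\jp v$. The linearised equation is
\[
\Tr g=Q(g,\mu)+Q(\mu,g)=Kg-\nu_0g,\qquad\iint(Kg)\phi=\int g\mu_*(\phi'+\phi_*'-\phi_*)\dd\Gamma .
\]
We follow the compactness method of Vidav \cite{Vidav}, with a splitting in the spirit of \cite{GMM}. Since $\int_0^12c\,(c^3+(1-c^2)^{3/2})\dd c=\frac45$, for all sufficiently large $R$ we have
\begin{equation}\label{eq:contr}
a^2\int(w\cdot\omega)_+\mu_*\big(\jp{v'}^3+\jp{v_*'}^3+\jp{v_*}^3\big)\dd v_*\dd\omega\le\tfrac9{10}\,\nu_0(v)\jp v^3\qquad(|v|>R).
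\end{equation}
Set $K_<g=K(\one_{\{|v|\le R\}}g)$ and $K_>=K-K_<$. Then $\|K_>g\|_3\le\frac9{10}\|\nu_0g\|_3$, and the operators $K_<:L^1\to L^1_4$ and $K:L^1_4\to L^1_3$ are bounded.

Let $S_0(t)g=e^{-\nu_0t}g(x-tv,v)$. For a small $\beta>0$,
\[
\int_0^\infty e^{\beta t}\|K_>S_0(t)g\|_3\dd t\le\tfrac{19}{20}\|g\|_3 .
\]
The Dyson series for the perturbation $K_>$ therefore converges. It defines a strongly continuous semigroup $S_1$ on $L^1_3$ with $\|S_1(t)\|\le Ce^{-\beta t}$ and $\int_0^\infty\|S_1(t)g\|_4\dd t\le C\|g\|_3$. Adding the bounded operator $K_<$ gives the semigroup $S$ of the linearised equation, whose orbits lie in $\mathcal X_3$.

If $g\in\mathcal X_3([0,T])$ solves $\Tr g=Kg-\nu_0g+E$, then
\[
\frac{\mathrm d}{\mathrm dt}\|g\|_3+\frac1{10}\|\nu_0g\|_3\le C\|g\|_3+\|E\|_3 .
\]
In this section we compute $N_3$ with $\ell=\frac12(\frac12-a)$. The last inequality and the equation give
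\begin{equation}\label{eq:maxreg}
N_3(g)\le C_T\Big(\|g(0)\|_3+\int_0^T\|E\|_3\dd t\Big),
\end{equation}
where $C_T\ge1$ is nondecreasing in $T$ and otherwise depends only on $a$ and $M$.

\begin{lem}\label{lem:compactop}
For each $s>0$, the operator $KS_0(s)K_<$ is compact on $L^1_3$.
\end{lem}

\begin{proof}
In the weak form of $K$, a particle $(x,v)$ and parameters $(v_*,\omega)$ produce a particle $(x+\iota a\omega,u)$, where $(\iota,u)$ is one of $(0,v')$, $(1,v_*')$, $(1,v_*)$. A second collision, with parameters $(u_*,\tilde\omega)$, produces $(\tilde\iota,\tilde u)$ from $u$ in the same way. So our operator is a signed sum of nine operators
\[
g\longmapsto\iint_{|v|\le R}g(x,v)\,\pi_{x,v}\dd x\dd v .
\]
Here $\pi_{x,v}$ is the image of the measure on $(\R^3\times\Sp^2)^2$ with density
\[
a^4((v-v_*)\cdot\omega)_+\,\mu(v_*)\,e^{-s\nu_0(u)}\,((u-u_*)\cdot\tilde\omega)_+\,\mu(u_*)
\]
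under the map $\Phi_{x,v}(v_*,\omega,u_*,\tilde\omega)=(x+\iota a\omega+su+\tilde\iota a\tilde\omega,\ \tilde u)$. It suffices to show that $(x,v)\mapsto\pi_{x,v}$ is continuous with values in $L^1_3$, since its range over $|v|\le R$ is then compact.

We claim that $\Phi_{x,v}$ is a submersion almost everywhere. It is real analytic on a connected manifold, so one point of full rank is enough. Any $u\ne v$ is produced by taking $v_*=u$, with $\omega$ parallel to $v-u$ in the first case and orthogonal to $v-u$ in the other two. Locally $\omega$ can be chosen as a smooth function of the direction of $v-u$. We make the same choice in the second collision. This gives a smooth family of parameters indexed by $(u,\tilde u)$. Along it, at $\tilde u=0$ and for large $|u|$, the Jacobian of $\Phi_{x,v}$ is $\det(s\,\mathrm{Id}+O(|u|^{-1}))\ne0$. The claim follows.

The density above, multiplied by $\jp{\tilde u}^3$, is continuous and has an integrable majorant independent of $|v|\le R$. Fix $(x_0,v_0)$. Up to a uniformly small error, we may cut it off to a compact set on which $\Phi_{x_0,v_0}$ is a submersion. By a partition of unity we reduce to a chart in which $\Phi_{x,v}$, completed by four coordinates, is a diffeomorphism that depends smoothly on $(x,v)$ near $(x_0,v_0)$. There the change of variables formula shows that the image measure has a density, which varies continuously in $L^1$.
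\end{proof}

\begin{prp}\label{prp:linear}
Assume \eqref{eq:static}, and let $\mathcal Z=\{g\in L^1_3:\iint(1,v,|v|^2)g=0\}$. There are $C,\gamma_0>0$, depending only on $a$ and $M$, such that $\|S(t)g\|_3\le Ce^{-\gamma_0t}\|g\|_3$ for all $g\in\mathcal Z$.
\end{prp}

\begin{proof}
Let $\star$ denote convolution in time. The Duhamel formulas $S=S_1+S\star K_<S_1$ and $S=S_0+S\star KS_0$ give
\[
S=S_1+S_0\star K_<S_1+S\star(KS_0K_<)\star S_1 .
\]
The first two terms decay exponentially. The last is compact at each time by Lemma~\ref{lem:compactop}, because a strong integral of a bounded family of compact operators over a finite measure space is compact \cite{Voigt}. So $S$ is quasi-compact, and so is its restriction to the invariant subspace $\mathcal Z$, which has finite codimension. A quasi-compact semigroup decays exponentially if its generator has no eigenvalue $\lambda$ with $\re\lambda\ge0$ \cite[Section V.3]{EN}.

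Suppose that $S(t)g=e^{\lambda t}g$ with $0\ne g\in\mathcal Z$ and $\re\lambda\ge0$. Then $g\in L^1_4$, since the orbit lies in $\mathcal X_3$. By translation invariance we may take $g=e^{i\xi\cdot x}G(v)$ with $\xi\in2\pi\Z^3$.

\emph{Gaussian decay.} Let $\bar K$ be the operator on functions of $v$ obtained from $K$ by giving all three terms a plus sign. The eigenvalue equation implies $\nu_0|G|\le\bar K|G|$. The diameter enters $\bar K$ only as a prefactor, so the classical formulas for the linearised hard sphere operator apply \cite{Grad}. They bound the kernel of $\mu^{-1/2}\bar K\mu^{1/2}$ by
\[
C\big(|v-u|+|v-u|^{-1}\big)e^{-|v-u|^2/8},
\]
which is in $L^1\cap L^2$ as a function of $v-u$. Hence $\psi_0=\bar K(\one_{\{|v|\le R\}}|G|)$ lies in $L^2(\mu^{-1})$. The positive operator $\Pi=\bar K\one_{\{|v|>R\}}\nu_0^{-1}$ has norm at most $C/R$ on this space, and we enlarge $R$ so that $C/R<1$. By \eqref{eq:contr} it has norm at most $\frac9{10}$ on $L^1_3$. Iterating $\nu_0|G|\le\psi_0+\Pi(\nu_0|G|)$, we get $\nu_0|G|\le\sum_{j\ge0}\Pi^j\psi_0\in L^2(\mu^{-1})$.

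\emph{The linearised $H$-theorem.} We may therefore test with $\bar h$, where $h=g/\mu$. Put $\Sigma=h+h_*$ and $\Sigma'=h'+h_*'$. By \eqref{eq:weak},
\[
\re\lambda\int\frac{|G|^2}\mu\dd v=\frac12\re\int\mu\mu_*\,\Sigma\,\overline{(\Sigma'-\Sigma)}\dd\Gamma=\frac14\int\mu\mu_*\big(|\Sigma'|^2-|\Sigma|^2-|\Delta h|^2\big)\dd\Gamma .
\]
The first two terms on the right add up to $-\frac{a^2}4\int(w\cdot\omega)\mu\mu_*|\Sigma|^2$. In this integral the terms $|h|^2$ and $|h_*|^2$ are odd in $\omega$ and drop out. The cross term is given by Lemma~\ref{lem:pot}, applied to $e^{\lambda t}g$. We arrive at
\[
\re\lambda\,\Big(\int\frac{|G|^2}\mu\dd v+\widehat{\one_B}(\xi)\Big|\int G\dd v\Big|^2\Big)=-\frac14\int\mu\mu_*|\Delta h|^2\dd\Gamma .
\]
The bracket is positive, by \eqref{eq:static} and $|\int G|^2\le M\int|G|^2/\mu$. So $\Delta h=0$ for $w\cdot\omega>0$, and then for both signs by the collision involution. With $\eta=G/\mu$, this reads
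\[
\eta(v')-\eta(v)+e^{ia\xi\cdot\omega}\big(\eta(v_*')-\eta(v_*)\big)=0\quad\text{almost everywhere}.
\]

If $\xi=0$, then $\eta$ is a collision invariant, and hence a combination of $1$, $v$ and $|v|^2$. Since $g\in\mathcal Z$, it vanishes. If $\xi\ne0$, we compare $\omega$ with $-\omega$, which gives the same $v'$ and $v_*'$. As $\sin(a\xi\cdot\omega)\neq0$ almost everywhere, both differences vanish, and $\eta$ is a nonzero constant. The computation in \eqref{eq:force} then gives $Q(g,\mu)+Q(\mu,g)=-\mu\,v\cdot\nabla(\one_B*\rho_g)$. The eigenvalue equation becomes
\[
\lambda+i\,\xi\cdot v\,\big(1+M\widehat{\one_B}(\xi)\big)=0\quad\text{for almost every }v,
\]
which contradicts \eqref{eq:static}.
\end{proof}

\subsection{The nonlinear equation}

\begin{proof}[Proof of Theorem \ref{thm:exp}]
By Lemma~\ref{lem:static} we may assume \eqref{eq:static}. The function $g=f-\mu$ takes values in $\mathcal Z$ and solves the linearised equation with source $E=Q(g,g)$. By \eqref{eq:Qk} and \eqref{eq:bil}, on any interval,
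\[
\int\|Q(g,g)\|_3\dd t\le10\,N_3(g)^2 .
\]
Using Proposition~\ref{prp:linear}, choose $T=T(a,M)$ so that $S(T)$ has norm at most $\frac14$ on $\mathcal Z$. On $[t_0,t]$ with $t\le t_0+T$, \eqref{eq:maxreg} gives $N_3(g)\le C_T(\|g(t_0)\|_3+10N_3(g)^2)$. The left side is continuous in $t$ and equals $\|g(t_0)\|_3$ at $t=t_0$. So there is $\delta=\delta(a,M)>0$ such that $\|g(t_0)\|_3\le\delta$ implies $N_3(g)\le2C_T\|g(t_0)\|_3$ on $[t_0,t_0+T]$. We apply \eqref{eq:maxreg} to $g-S(\cdot-t_0)g(t_0)$ and decrease $\delta$ if necessary, to obtain
\[
\|g(t_0+T)\|_3\le\tfrac14\|g(t_0)\|_3+40C_T^3\|g(t_0)\|_3^2\le\tfrac12\|g(t_0)\|_3 .
\]
By iteration, $\|g(t_0)\|_3\le\delta$ implies
\begin{equation}\label{eq:local}
\|g(t)\|_3\le4C_T\delta\,e^{-\gamma(t-t_0)}\quad(t\ge t_0),\qquad\gamma=T^{-1}\log2 .
\end{equation}

It remains to show that there is $T_0=T_0(a,M,A)$ such that every solution satisfies $\|g(t_0)\|_3\le\delta$ at some time $t_0\le T_0$. If not, for each $n$ there is a solution with data \eqref{eq:data} that stays at distance more than $\delta$ from $\mu$ on $[0,2n^2]$. By \eqref{eq:unif}, its dissipation is at most $A'/n$ on some subinterval of length $2n$. We centre this subinterval at $0$ and apply Proposition~\ref{prp:compact}. Since $\mathcal E=\{M\}$, the values at time $0$ converge to $\mu$ in $L^1_3$ along a subsequence, which is a contradiction.

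The theorem now follows from \eqref{eq:mom} for $t\le T_0$, and from \eqref{eq:local} and $\|f_{\rm in}\|_3\ge M$ for $t\ge T_0$.
\end{proof}

\end{document}
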